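\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title{The Symplectic Cone of Blown-up Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete intersection surface of general type, blown up at any number of points. We show that every class allowed by the volume and Seiberg--Witten constraints is symplectic, with possible exceptions only on a locally finite union of linear subspaces of large codimension. This follows from a numerical criterion whose constant does not depend on the number of blow-ups. We do not decide whether exceptions occur.
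\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The symplectic cone of a closed oriented $4$-manifold $M$ is the open set
\[
\mathcal C_M=\{[\omega]\in H^2(M;\R)\;\vert\;\omega\mbox{ is symplectic and }\omega\wedge\omega>0\}.
\]
It lies in the cone $\mathcal P_M$ of classes of positive square, and it is further constrained by the Seiberg--Witten basic classes \cite{T}. It is known when $b^+=1$ \cite{LL}, for blow-ups of $T^4$ and of the K3 surface (\cite{LMS}, \cite{EV}), and for elliptic surfaces of positive Euler number \cite{DL2}. The last result completes work begun in \cite{DL} and \cite{H}. For K\"ahler surfaces the expected answer is the following (\cite{Li}, \cite{DL}).

\begin{conjecture}\label{conj}
Let $X$ be a minimal K\"ahler surface with $p_g>0$ and non-torsion canonical class $K$. Then $\mathcal C_X=\{\beta\in\mathcal P_X\;\vert\;\beta\cdot K\ne0\}$.
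\end{conjecture}

Li also asked whether, for $b^+>1$, volume is the only obstruction to blowing up a symplectic class (\cite{Li}, Section 3.3). Write classes on $M=X\#N\CPb$ as $\alpha=\beta-\sum\lambda_iE_i$ with $\beta\in H^2(X;\R)$. Together with the conjecture, a positive answer would say that $\mathcal C_M$ equals
\begin{equation}\label{Q}
\mathcal Q_M=\{\alpha\in\mathcal P_M\;\vert\;\beta\cdot K\neq0,\ \lambda_i\ne0\mbox{ for all }i\}.
\end{equation}
On surfaces of general type, symplectic classes outside the K\"ahler cone have been obtained by adding real parts of holomorphic $2$-forms \cite{Dr} and by inflating along negative curves \cite{LU}.

In this note $X$ is a smooth complete intersection surface of general type, $H$ is its hyperplane class, and $N\ge0$ is arbitrary. Our main result, Theorem \ref{main}, provides a constant $c>0$ depending only on $X$ with the following property. A class $\alpha\in\mathcal Q_M$ is symplectic as soon as some $x\in H^2(X;\Z)$ with $x\cdot H=0$ satisfies
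\[
0<\beta\cdot x<c\,\min\Big(\sqrt{\alpha^2},\ \frac{\alpha^2}{|\beta\cdot H|}\Big).
\]
The condition is automatic unless the projection of $\beta$ to $H^\perp$ is a real multiple of an integral class. It follows that $\mathcal Q_M\backslash\mathcal C_M$ lies in a locally finite union of linear subspaces of codimension $b_2(X)-2$. For the quintic this codimension is $51$. In particular, $\mathcal C_M$ is dense in $\mathcal P_M$ for every $N$. For $N=0$, density is Hamilton's weak form of Conjecture \ref{conj} \cite{H}.

This falls short of Conjecture \ref{conj} itself. We do not decide the remaining classes, and the method says nothing about surfaces with few diffeomorphisms, such as ball quotients.

Although $X$ is not a $T^2$-fibration, it contains a homologically essential Lagrangian torus $L$, and one such torus is enough. In Section \ref{glue} we sum along $L$ with a blown-up $T^2\times S^2$. This adds any amount of volume, together with exceptional spheres of any size, provided that $L$ has small positive area. In Section \ref{diff} we use diffeomorphisms to bring a given class close to a prescribed one, modulo multiples of $[L]$. In Section \ref{cone} we construct the forms to which the volume is added. They have prescribed pairing with $H$ and small volume, and we control how far they can be perturbed. The torus is constructed in the Appendix.

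Perturbing a Lagrangian torus, inflating along it and applying diffeomorphisms is the method used by Hamilton for elliptic surfaces \cite{H}. Dorfmeister and Li \cite{DL2} use diffeomorphisms to concentrate volume in one summand of a $T^2$-sum. The additional ingredient here is that $L$ is a component of the real locus of a fibered real surface. Three different closed forms then vanish on $L$, and their combinations reach both the light cone and the wall $K^\perp$.

Throughout, homology and cohomology are identified by Poincar\'e duality.

\section{\label{glue}The relative cone and the gluing formula}

\subsection{The constraints}

\begin{lemma}\label{nec}
Let $X$ be a minimal surface of general type with $p_g>0$, and let $M=X\#N\CPb$. Then $\mathcal C_M\subset\mathcal Q_M$. A symplectic form whose class has $\beta\cdot K>0$ and all $\lambda_i>0$ has canonical class $K+\sum E_i$.
\end{lemma}

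\begin{proof}
The basic classes of $M$ are $\pm K\pm E_1\pm\dots\pm E_N$, see \cite{FM}. By \cite{T}, the canonical class $K_\omega$ of a symplectic form is basic, and $[\omega]\cdot K_\omega>[\omega]\cdot B$ for every other basic class $B$. Let $B$ differ from $K_\omega$ in one sign. This shows that $[\omega]$ is positive on each of the signed summands of $K_\omega$, which gives both claims.
\end{proof}

The cone $\mathcal C_M$ is invariant under $\alpha\mapsto-\alpha$. It is also invariant under the reflections $E_i\mapsto-E_i$, which are induced by diffeomorphisms. Hence it suffices to study
\[
\mathcal Q^+_M=\{\alpha\in\mathcal P_M\;\vert\;\beta\cdot K>0,\ \lambda_i>0\mbox{ for all }i\}.
\]

\subsection{Ruled manifolds over $T^2$}

\begin{definition}[\cite{DL}]
Let $V\subset M$ be an oriented embedded surface. The relative symplectic cone $\mathcal C_M^V$ consists of the classes of orientation compatible symplectic forms that restrict to positive area forms on $V$.
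\end{definition}

Let $R=(T^2\times S^2)\#N\CPb$. Let $T=T^2\times\{pt\}$ and $S=\{pt\}\times S^2$ be chosen away from the blown-up points. The exceptional classes for the standard canonical class are the $E_i$ and the $[S]-E_i$. Applied to this canonical class, the description of the symplectic cone in \cite{LL} and of the relative cone in \cite{DL} (Section 2.4), both for $b^+=1$, gives the following. Its proof rests on Biran's relative inflation \cite{Bi}.

\begin{theorem}[\cite{LL}, \cite{DL}]\label{ruled}
Let $b,t,\lambda_1,\dots,\lambda_N$ be positive numbers with
\begin{equation}\label{room}
2bt>\sum\lambda_i^2,\qquad t>\lambda_i\ \mbox{ for all }i.
\end{equation}
Then $b[S]+t[T]-\sum\lambda_iE_i\in\mathcal C_R^T$.
\end{theorem}

\subsection{Summing along a torus}

\begin{lemma}\label{sum}
Let $L$ be an oriented torus of square zero in a closed oriented $4$-manifold $X$. Let $\beta_1\in\mathcal C_X^L$ and $b=\beta_1\cdot[L]$. If the positive numbers $t,\lambda_i$ satisfy (\ref{room}), then
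\[
\beta_1+t[L]-\sum\lambda_iE_i\in\mathcal C_{X\#N\CPb}.
\]
\end{lemma}

\begin{proof}
Give $R$ a form as in Theorem \ref{ruled}. The tori $L$ and $T$ have trivial normal bundles and the same area $b$, so the symplectic sum $X\#_{L=T}R$ is defined (\cite{Go}, \cite{MW}). The complement of a tubular neighborhood of $T$ is $(T^2\times D^2)\#N\CPb$. The gluing map is an isomorphism of circle bundles, so it extends to an identification of $T^2\times D^2$ with a tubular neighborhood $\nu L$. Thus the sum is $X\#N\CPb$.

By \cite{Go}, the class $\alpha'$ of the sum form agrees with $\beta_1$ on $X\backslash\nu L$ and takes the value $\lambda_i$ on $E_i$. Its square is the sum of the two squares,
\[
(\alpha')^2=\beta_1^2+2bt-\sum\lambda_i^2.
\]
The class $\alpha'+\sum\lambda_iE_i-\beta_1$ lies in $H^2(X;\R)$ and vanishes on $X\backslash\nu L$. It therefore equals $t'[L]$ for some $t'$. Comparing squares gives $2bt'=2bt$, so $t'=t$.
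\end{proof}

\section{\label{diff}Diffeomorphisms and periods}

From now on $X\subset\CP^{r+2}$ is a smooth complete intersection of multidegree $(d_1,\dots,d_r)$, where all $d_i\ge2$ and $\kappa=\sum d_i-r-3>0$. Then $X$ is simply connected, $K=\kappa H$, and $H$ is primitive. Put $d=H^2$. The oriented diffeomorphism type of the pair $(X,H)$ depends only on the multidegree. We fix a Euclidean norm $|\cdot|$ on $H^2(X;\R)$.

\subsection{The primitive lattice}

Let $\Lambda=H^\perp\subset H^2(X;\Z)$, and let $\Lambda^*\subset\Lambda_\R=\Lambda\otimes\R$ be the dual lattice. The lattice $\Lambda$ is even because $K$ is characteristic, and $\Lambda^*/\Lambda$ is cyclic of order $d$. Its signature is $(2p_g,b^-)$. Here $p_g\ge4$, and the inequality $K^2\le9\chi(\mathcal O_X)$ gives $b^-\ge p_g$. Two applications of Corollary 1.13.5 in \cite{Ni} give an orthogonal splitting
\[
\Lambda=U_1\oplus U_2\oplus\Lambda_0,
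\]
where $U_i$ has a basis $e_i,f_i$ with $e_i^2=f_i^2=0$ and $e_i\cdot f_i=1$.

For $e,x\in\Lambda$ with $e^2=e\cdot x=0$, the Eichler transvection
\begin{equation}\label{eich}
\tau_{e,x}(y)=y+(y\cdot e)\,x-(y\cdot x)\,e-\tfrac12x^2\,(y\cdot e)\,e
\end{equation}
is an isometry of $H^2(X;\Z)$ fixing $H$. Let $\Gamma$ be the group generated by these maps. We use two known results.

\begin{theorem}[Beauville \cite{Be}, Ebeling \cite{Eb}]\label{mono}
Every element of $\Gamma$ is induced by an orientation preserving diffeomorphism of $X$.
\end{theorem}

Indeed, these authors show that the monodromy group of the family of smooth complete intersections of our multidegree consists of the isometries of $\Lambda$ that have real spinor norm one and act trivially on $\Lambda^*/\Lambda$. The maps (\ref{eich}) have both properties. A diffeomorphism of $X$ preserving orientation can be isotoped to fix a ball pointwise. Hence $\Gamma$, acting trivially on the $E_i$, preserves $\mathcal C_M$.

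\begin{theorem}[Eichler's criterion; \cite{GHS}, Proposition 3.3]\label{crit}
Two primitive vectors of $\Lambda^*$ with the same square and the same image in $\Lambda^*/\Lambda$ lie in one $\Gamma$-orbit.
\end{theorem}

This gives a normal form. Let $\xi\in\Lambda^*$ be primitive, and let $\xi_0$ be its component in $\Lambda_0^*$. Then $\xi^2-\xi_0^2$ is an even integer $2n$, and
\begin{equation}\label{normal}
f_i+ne_i+\xi_0\in\Gamma\xi\qquad\mbox{for }i=1,2.
\end{equation}

\subsection{Classes with a small period}

\begin{definition}
The \underline{periods} of $v\in\Lambda_\R$ are the numbers $v\cdot x$ with $x\in\Lambda$. We call $v$ \underline{rational} if it is a real multiple of an element of $\Lambda$, and \underline{irrational} otherwise.
\end{definition}

A nonzero rational $v$ can be written as $\rho\xi$ with $\rho>0$ and $\xi$ primitive in $\Lambda^*$. Its group of periods is then $\rho\Z$. The periods of an irrational $v$ are dense in $\R$.

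\begin{lemma}\label{small}
If $v\in\Lambda_\R$ has a period in $(0,\delta)$, then $0<\gamma v\cdot e_1<\delta$ for some $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $v=\rho\xi$ is rational. Then $\rho<\delta$, and (\ref{normal}) with $i=1$ gives $\gamma$ with $\gamma v\cdot e_1=\rho$.

Suppose now that $v$ is irrational. Call $e\in\Lambda$ \emph{split} if $e^2=0$ and $e\cdot\Lambda=\Z$. By Theorem \ref{crit}, the split vectors form the orbit $\Gamma e_1$. It therefore suffices to find a split $e$ with $0<|v\cdot e|<\delta$, and we may replace $v$ by any element of $\Gamma v$.

The vectors $e_2$ and $f_2+x-\frac12x^2e_2$, for $x\in\Lambda$ orthogonal to $U_2$, are split. Hence the split vectors span $\Lambda$, and those lying in $\Lambda_1=U_2\oplus\Lambda_0$ span $\Lambda_1$. By the first fact we may assume $v\cdot e_1\ne0$. After applying some $\tau_{e_1,x}$ with $x\in\Lambda_1$, we may also assume that $v$ is not orthogonal to $\Lambda_1$.

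We claim that there are $g\in\{e_1,f_1\}$ and a split $u\in\Lambda_1$ such that $v\cdot g$ and $v\cdot u$ are linearly independent over $\Q$. Otherwise $v\cdot u\in\Q\,(v\cdot e_1)$ for all split $u\in\Lambda_1$. One of these numbers is nonzero, so also $v\cdot f_1\in\Q\,(v\cdot e_1)$. Then $v$ is rational, a contradiction.

For $g$ and $u$ as in the claim, the numbers $v\cdot(mg+nu)$ with $m,n$ coprime are nonzero and come arbitrarily close to $0$. All the vectors $mg+nu$ are split.
\end{proof}

\begin{lemma}\label{move}
Let $\ell\in\Lambda$ be nonzero with $\ell^2=0$. There is a constant $C_1$ with the following property. Suppose that $v\in\Lambda_\R$ has a period in $(0,\delta)$, and that $w\in\Lambda_\R$ satisfies $w\cdot\ell=0$. Then there are $\gamma\in\Gamma$, $\eta\in\Lambda_\R$ and $t\in\R$ with
\[
\gamma v=w+\eta+t\ell,\qquad \eta\cdot\ell>0,\qquad|\eta|\le C_1\delta.
\]
\end{lemma}

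\begin{proof}
By Lemma \ref{small} we may assume $0<v\cdot e_1<\delta$. Write $\ell=m\xi$ with $m>0$ and $\xi$ primitive in $\Lambda^*$. Let $\xi'$ be the normal form (\ref{normal}) of $\xi$ with $i=2$. For each $j\in\Z$ the vector $\xi'+je_1$ is primitive in $\Lambda^*$, has square zero, and is congruent to $\xi$ modulo $\Lambda$. So it lies in $\Gamma\xi$. Choose $j$ with
\[
0<v\cdot(\xi'+je_1)\le v\cdot e_1.
\]
After moving $v$ by $\Gamma$ again, we may thus assume that $b=v\cdot\ell$ lies in $(0,m\delta)$.

Fix $z\in\Lambda_\R$ with $z\cdot\ell=1$. The group $\Lambda\cap\ell^\perp$ is a lattice in the hyperplane $\ell^\perp\subset\Lambda_\R$; let $D$ be its covering radius. Since $v-bz-w\in\ell^\perp$, there is $x\in\Lambda\cap\ell^\perp$ with
\[
|v-bz-w+bx|\le Db.
\]
Put $\eta=v+bx-w$. Then $\eta\cdot\ell=b>0$ and $|\eta|\le(D+|z|)\,m\delta$. By (\ref{eich}), $\tau_{\ell,x}(v)$ differs from $v+bx=w+\eta$ by a multiple of $\ell$.
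\end{proof}

The constant $C_1$ does not depend on $w$. This is what makes the criterion below uniform.

\section{\label{cone}Symplectic cone of blown-up complete intersections}

\subsection{Forms of small volume}

Let $\omega$ be the restriction of the Fubini--Study form, with $[\omega]=H$. Let $\omega_{\CP^1}$ be a positive area form of total area one. We choose the complex structure on $X$ according to the next lemma, which is proved in the Appendix.

\begin{lemma}\label{model}
For each multidegree with $\kappa>0$ there is a smooth complete intersection $X$ with an embedded torus $L$, a surjective holomorphic map $f:X\to\CP^1$ and a holomorphic $2$-form $\sigma$ such that:
\begin{enumerate}
\item the zero divisor $Z$ of $\sigma$ is smooth, connected and disjoint from $L$;
\item the forms $\omega$, $f^*\omega_{\CP^1}$ and $\mathrm{Im}\,\sigma$ restrict to zero on $L$;
\item the form $\mathrm{Re}\,\sigma$ restricts to an area form on $L$.
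\end{enumerate}
\end{lemma}

Orient $L$ and put $\ell=[L]$. By (2), $L$ is a Lagrangian torus for $\omega$, so $\ell\in\Lambda$ and $\ell^2=0$. By (3), $\ell\ne0$. The classes $F=[f^*\omega_{\CP^1}]$ and $\Sigma=[\mathrm{Im}\,\sigma]$ satisfy
\[
F^2=0,\quad F\cdot H>0,\quad\Sigma^2>0,\quad\Sigma\cdot H=0,\quad F\cdot\ell=\Sigma\cdot\ell=0.
\]
For $k,q>0$ define
\[
\mu(k,q)=\min(\sqrt q,\ q/k).
\]

\begin{lemma}\label{base}
There are constants $c_2,C_2>0$ such that for all $k,q>0$ there is a class $\beta_0\in H^2(X;\R)$ with the following properties:
\begin{enumerate}
\item $\beta_0\cdot H=k$, $\ \beta_0\cdot\ell=0$, $\ \beta_0^2\le q/4$ and $|\beta_0|\le C_2(k+\sqrt q)$;
\item $\beta_0+\eta\in\mathcal C_X^L$ for every $\eta\in\Lambda_\R$ with $\eta\cdot\ell>0$ and $|\eta|\le c_2\,\mu(k,q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose representatives for the classes $\eta$. Let $W$ be an open tubular neighborhood of $Z$ whose closure lies in a larger tubular neighborhood disjoint from $L$. A class in $\Lambda_\R$ pairs trivially with $[Z]=\kappa H$. Since $Z$ is connected, the class has a closed representative vanishing on $W$. By adding an exact form supported near $L$, we can make its restriction to $L$ a constant multiple of a fixed positive area form. Doing this for a basis gives a linear map $\eta\mapsto\theta_\eta$ into closed forms such that
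\begin{itemize}
\item $[\theta_\eta]=\eta$ and $\theta_\eta=0$ on $W$;
\item $\theta_\eta|_L$ is a positive area form whenever $\eta\cdot\ell>0$;
\item $\|\theta_\eta\|_{C^0}\le C|\eta|$ in the K\"ahler metric, for a fixed constant $C$.
\end{itemize}
We will take $\beta_0=[\Omega]$, where $\Omega$ is a linear combination of the three forms in Lemma \ref{model}(2). Then $\Omega|_L=0$. For (2) it therefore suffices to show that $(\Omega+\theta_\eta)^2>0$ everywhere.

\medskip
{\bf Case 1: $k^2\le dq/8$.} Put
\[
\Omega=a\,\omega+u\,\mathrm{Im}\,\sigma,\qquad a=\frac kd,\quad u=\sqrt{\frac q{8\Sigma^2}}.
\]
Then $\beta_0\cdot H=k$ and $\beta_0^2=k^2/d+q/8\le q/4$, and the bound on $|\beta_0|$ is clear.

The forms $\omega$ and $\mathrm{Im}\,\sigma$ are self-dual and pointwise orthogonal. So $\Omega$ is self-dual and nowhere zero, and hence symplectic, as in \cite{Dr}. This settles the points of $W$, where $\theta_\eta=0$. On the compact set $X\backslash W$ the function $|\mathrm{Im}\,\sigma|$ has a positive minimum. There $|\Omega|\ge u\,|\mathrm{Im}\,\sigma|\ge c'\sqrt q$ for a fixed $c'>0$. If $c_2$ is small, then $|\theta_\eta|<|\Omega|/2$ on this set, and so
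\[
|(\Omega+\theta_\eta)^+|>|\Omega|/2>|(\Omega+\theta_\eta)^-|.
\]
This means that $(\Omega+\theta_\eta)^2>0$.

\medskip
{\bf Case 2: $k^2>dq/8$.} Put
\[
\Omega=a\,\omega+s\,f^*\omega_{\CP^1},\qquad a=\frac q{8k},\quad s=\frac{k-ad}{F\cdot H}.
\]
We have $0<a<k/d$ and $0<s<k/(F\cdot H)$, which bounds $|\beta_0|$. Moreover $\beta_0\cdot H=k$ and
\[
\beta_0^2=a^2d+2as\,F\cdot H\le2ak=q/4.
\]
Since $|\eta|\le c_2q/k=8c_2a$, the form $a\omega+\theta_\eta$ tames the complex structure if $c_2$ is small. The form $s f^*\omega_{\CP^1}$ is nonnegative on complex lines. Hence $\Omega+\theta_\eta$ also tames the complex structure, and its square is positive.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{main}
Let $X$ be a smooth complete intersection surface of general type. There is a constant $c>0$ with the following property. Let $N\ge0$, let $M=X\#N\CPb$, and let $\alpha=\beta-\sum\lambda_iE_i\in\mathcal Q_M$. If some $x\in H^2(X;\Z)$ with $x\cdot H=0$ satisfies
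\begin{equation}\label{hyp}
0<\beta\cdot x<c\,\min\Big(\sqrt{\alpha^2},\ \frac{\alpha^2}{|\beta\cdot H|}\Big),
\end{equation}
then $\alpha\in\mathcal C_M$.
\end{theorem}

\begin{proof}
We may assume $\alpha\in\mathcal Q_M^+$. Put $k=\beta\cdot H$, $q=\alpha^2$ and $\mu=\mu(k,q)$. Note that
\begin{equation}\label{mu}
\mu^2\le q,\qquad\mu\,(k+\sqrt q)\le2q.
\end{equation}
Fix $C_0$ with $|y\cdot y'|\le C_0|y||y'|$ on $H^2(X;\R)$. Let $C_1$ be the constant of Lemma \ref{move} for $\ell=[L]$. Choose $c$ so small that $\epsilon=C_1c$ satisfies
\begin{equation}\label{eps}
\epsilon\le c_2,\qquad C_0(4C_2\epsilon+\epsilon^2)\le\tfrac14,\qquad C_0|\ell|\,\epsilon\le\tfrac12 .
\end{equation}
This choice depends only on $X$.

{\bf 1. Moving the class.} Let $\beta_0$ be given by Lemma \ref{base}. Write
\[
\beta=\tfrac kdH+v,\qquad\beta_0=\tfrac kdH+w,\qquad v,w\in\Lambda_\R.
\]
Then $w\cdot\ell=0$, and by (\ref{hyp}) the class $v$ has a period in $(0,c\mu)$. Lemma \ref{move} gives $\gamma\in\Gamma$ with
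\[
\gamma\beta=\beta_1+t\ell,\qquad\beta_1=\beta_0+\eta,\qquad\eta\cdot\ell>0,\qquad|\eta|\le\epsilon\mu.
\]
By Lemma \ref{base}(2), $\beta_1\in\mathcal C_X^L$. By (\ref{mu}) and (\ref{eps}),
\[
\beta_1^2\le\frac q4+2C_0C_2(k+\sqrt q)\,\epsilon\mu+C_0\epsilon^2\mu^2\le\frac q2 .
\]
The area $b=\beta_1\cdot\ell=\eta\cdot\ell$ of the torus satisfies $0<b\le\sqrt q/2$.

{\bf 2. Summing.} Since $\gamma$ is an isometry, $\beta_1^2+2bt=\beta^2=q+\sum\lambda_i^2$. Therefore
\[
2bt\ge\frac q2+\sum\lambda_i^2>\sum\lambda_i^2 .
\]
In particular $t>0$. For each $i$ we also have
\[
2bt\ge\frac q2+\lambda_i^2\ge\sqrt{2q}\,\lambda_i>2b\lambda_i,
\]
so $t>\lambda_i$. Thus (\ref{room}) holds, and Lemma \ref{sum} shows that
\[
\gamma\alpha=\beta_1+t\ell-\sum\lambda_iE_i\in\mathcal C_M.
\]
By Theorem \ref{mono}, $\alpha\in\mathcal C_M$.
\end{proof}

\subsection{The remaining classes}

For a primitive $\xi\in\Lambda^*$ let
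\[
\Pi_\xi=\mathrm{span}(H,\xi,E_1,\dots,E_N)\subset H^2(M;\R).
\]
This subspace has codimension $b_2(X)-2$. As before, $v$ denotes the projection of $\beta$ to $\Lambda_\R$.

\begin{cor}\label{rest}
Let $X$ and $M$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If $v$ is irrational, then $\alpha\in\mathcal C_M$ if and only if $\alpha\in\mathcal Q_M$.
\item Every point of $\mathcal Q_M$ has a neighborhood in which $\mathcal Q_M\backslash\mathcal C_M$ is contained in finitely many of the subspaces $\Pi_\xi$. In particular, $\mathcal C_M$ is dense in $\mathcal P_M$.
\item For each $\varepsilon\in(0,1)$, the classes in $\mathcal Q_M\backslash\mathcal C_M$ with
\[
\alpha^2\ge\varepsilon\Big((\beta\cdot H)^2+\sum\lambda_i^2\Big)
\]
lie in the subspaces $\Pi_\xi$ for $\xi$ in finitely many $\Gamma$-orbits. These orbits can be chosen independently of $N$.
\item The set of classes of symplectic forms with canonical class $K+\sum E_i$ is $(b_2(X)-4)$-connected. The cone $\mathcal C_M$ has exactly $2^{N+1}$ components.
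\end{enumerate}
\end{cor}

\begin{proof}
Write $k=|\beta\cdot H|$ and $q=\alpha^2$. By Theorem \ref{main}, a class in $\mathcal Q_M\backslash\mathcal C_M$ either has $v=0$, and then lies in every $\Pi_\xi$, or has
\begin{equation}\label{exc}
v=\rho\xi,\qquad\xi\in\Lambda^*\mbox{ primitive},\qquad\rho\ge c\,\mu(k,q).
\end{equation}
Together with Lemma \ref{nec}, this proves (1).

On a compact subset of $\mathcal Q_M$, the norm $|v|$ is bounded above and $\mu(k,q)$ is bounded below. Then (\ref{exc}) bounds $|\xi|$, which proves (2).

Under the hypothesis of (3) we have $\mu(k,q)\ge\sqrt{\varepsilon q}$ and
\[
|v^2|=\Big|q+\sum\lambda_i^2-\frac{k^2}d\Big|\le\frac{2q}\varepsilon .
\]
Hence (\ref{exc}) gives $|\xi^2|\le2/(c\varepsilon)^2$. Now $\xi^2\in\frac1d\Z$ and $\Lambda^*/\Lambda$ is finite, so Theorem \ref{crit} leaves finitely many orbits.

By Lemma \ref{nec} and its proof, the set in (4) is $\mathcal C_M\cap\mathcal Q_M^+$. Choose a maximal positive subspace $P\subset H^2(X;\R)$ containing $H$, and let $p$ be the projection of $\alpha$ to $P$. The map
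\[
\alpha\mapsto\big(p,\ (\alpha-p)/\sqrt{p^2}\big)
\]
identifies $\mathcal Q_M^+$ with the product of an open half-space and an open convex set. So $\mathcal Q_M^+$ is contractible. By (2) and general position, the open subset $\mathcal C_M\cap\mathcal Q_M^+$ is $(b_2(X)-4)$-connected. Finally, the sign changes permute the $2^{N+1}$ components of $\mathcal Q_M$ transitively and preserve $\mathcal C_M$.
\end{proof}

\begin{remark}
Part (1) answers Li's blow-up question on $X$ for every symplectic class whose projection to $H^\perp$ is irrational. The symplectic form produced depends on the $\lambda_i$. We do not claim that a single form on $X$ admits all ball packings allowed by volume.
\end{remark}

\section{Appendix}

We construct the surface of Lemma \ref{model} as a real surface having a torus in its real locus.

\begin{proof}[Proof of Lemma \ref{model}]
Let $x_0,\dots,x_{r+2}$ be homogeneous coordinates. If $r=1$, put
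\[
Q_1=(x_1^2+x_2^2+x_3^2+3x_0^2)^2-16x_0^2(x_1^2+x_2^2).
\]
If $r\ge2$, put
\[
Q_1=x_1^2+x_2^2-x_0^2,\qquad Q_2=x_3^2+x_4^2-x_0^2,\qquad Q_i=x_{i+2}\quad(3\le i\le r).
\]
In the real affine chart $x_0=1$, these equations cut out a torus $L_0$ transversally. The degrees $n_i=\deg Q_i$ satisfy $n_i\le d_i$ and $\sum n_i\le r+3<\sum d_i$. So we can fix $j$ with $n_j<d_j$.

{\bf 1. The surface and the torus.} Consider systems $G_1=\dots=G_r=0$ in which $G_i$ is an arbitrary form of degree $d_i$ for $i\ne j$, and
\[
G_j=AB+A'B',\qquad\deg A=\deg A'=n_j,\quad\deg B=\deg B'=d_j-n_j.
\]
A general such system defines a smooth complete intersection. Indeed, by Bertini's theorem a general hypersurface $G_j=0$ is smooth away from $\{A=A'=0\}$. Along this locus $dG_j=B\,dA+B'\,dA'$, with $dA$ and $dA'$ independent. So the singular set is $\{A=A'=B=B'=0\}$, which has dimension $r-2$ and is empty if $r=1$. The intersection of the other $r-1$ general hypersurfaces misses this set, and Bertini's theorem applies again.

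The parameters defining smooth complete intersections thus form a nonempty Zariski open set. This set contains real points arbitrarily close to
\[
A=Q_j,\quad B=x_0^{d_j-n_j},\quad A'=B'=0,\quad G_i=Q_i\,x_0^{d_i-n_i}\ \ (i\ne j).
\]
Let $X$ be defined by such a real point. By transversality, $L_0$ persists as a torus $L$ in the real locus of $X$, contained in the chart $x_0\ne0$. The Fubini--Study form vanishes on $\mathbb{RP}^{r+2}$, so $\omega|_L=0$.

{\bf 2. The map.} As $X$ is a smooth complete intersection, $dG_j$ does not vanish on it. Hence $A,A',B,B'$ have no common zero on $X$, and
\[
f=[A:A']=[-B':B]
\]
defines a holomorphic map $X\to\CP^1$. For $[y:y']\in\CP^1$, consider the $r+1$ equations
\[
y'A-yA'=0,\qquad yB+y'B'=0,\qquad G_i=0\quad(i\ne j).
\]
They have a common solution in $\CP^{r+2}$. The first two imply $G_j=0$, so this solution lies on $X$, and $f$ maps it to $[y:y']$. Thus $f$ is surjective. Since $f(L)\subset\mathbb{RP}^1$, the form $f^*\omega_{\CP^1}$ vanishes on $L$.

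{\bf 3. The holomorphic form.} By Bertini's theorem there is a real form $P$ of degree $\kappa$, arbitrarily close to $x_0^\kappa$, whose divisor $Z$ on $X$ is smooth. This divisor is connected because it is ample, and it misses $L$. Let $\sigma$ be the holomorphic $2$-form associated to $P$ by adjunction. Its divisor is $Z$. In the chart $x_0=1$, wherever $x_a,x_b$ are local coordinates on $X$, it is given by
\[
\sigma=\pm\,\frac{P\;dx_a\wedge dx_b}{\det\big(\partial G_i/\partial x_m\big)_{m\ne0,a,b}} .
\]
This expression has real coefficients, so $\mathrm{Im}\,\sigma|_L=0$. At each point of $L$, the form $\sigma$ is nonzero and a real basis of $TL$ is a complex basis of $TX$. Hence $\mathrm{Re}\,\sigma|_L=\sigma|_L$ vanishes nowhere.
\end{proof}

\end{document}
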